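\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\De}{\mathrm d}
\newcommand{\cc}{\mathrm c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{cov}

\title[Scaling limit of the weakly pinned membrane model]{A universal scaling limit for the weakly pinned membrane model in dimensions two and three}
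\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the membrane model on $\Z^d$, $d=2,3$, with an even, uniformly convex interaction and a $\delta$-pinning reward $\eps$ at height $0$. We prove that, as $\eps\to0$, the field and its pinned sites converge in infinite volume, on the length scale $\eps^{-2/(3d-4)}$, to a limit which does not depend on the interaction. The limit is a continuous, Euclidean invariant, non-Gaussian field with exponentially decaying covariances. This gives the exact critical asymptotics of the free energy, of the density of pinned sites and of the covariances. The proof uses a Peierls argument, coupling estimates in weighted norms, and a uniqueness theorem for a continuum point process which we derive from its scaling symmetry.
\end{abstract}
\maketitle

\section{Introduction}

An effective interface model describes a surface by a random height function $\varphi=\{\varphi_x\}_{x\in\Z^d}$ with the formal law
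\[
P(\De\varphi)=\frac1Z\exp[-H(\varphi)]\prod_x\De\varphi_x .
\]
In the gradient models, $H$ is a sum of convex functions of the nearest-neighbor differences of $\varphi$, and correlations have long range. This changes if the surface is attracted to the plane of height $0$. In $\delta$-pinning one replaces each $\De\varphi_x$ by $\De\varphi_x+\eps\delta_0(\De\varphi_x)$. For every $\eps>0$ the variance is then bounded and the covariances decay exponentially, even in dimension two \cite{BB,DV,IV}. Thus $\eps=0$ is a critical point. For Gaussian gradient models the behavior of the variance and of the mass near this point was found in \cite{BV}; see \cite{Vel} for a survey.

The membrane model has the Hamiltonian
\[
H(\varphi)=\sum_xU(\Delta\varphi_x),
\]
where $\Delta$ is the discrete Laplacian. For $d=2$ it is the basic model of a membrane which resists bending but is under no tension \cite{Lip}. The random walk representations behind the results above are not available for it. For quadratic $U$, Bolthausen, Cipriani and Kurt \cite{BCK} proved exponential decay of the pinned covariances in $d\ge5$, and left the dimensions $d\le4$ open. Schweiger \cite{Sch} treated all $d\geq4$, constructed the thermodynamic limit, and estimated the variance and the mass for small $\eps$. In $d=1$ weak pinning does not localize the field \cite{CD}. In $d=2,3$, Sakagawa \cite{Sak} showed that the free energy of the Gaussian model is positive for every $\eps>0$. For scaling limits without pinning we refer to \cite{CDH} in the Gaussian case and to \cite{Tho} for convex $U$. The effect of restricting the heights to the integers was studied recently in \cite{CDH2}.

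The subject of this paper is the critical behavior in $d=2,3$. Over a distance $\ell$ the membrane fluctuates by $\ell^{(4-d)/2}$. If the pinned sites have spacing $\ell$, a given site should therefore be pinned with probability of order $\eps\ell^{-(4-d)/2}$. Equating this with $\ell^{-d}$ gives
\[
\ell\approx\eps^{-2/(3d-4)} .
\]
We prove that on this scale the whole model has a limit, in infinite volume, which is the same for all even and uniformly convex $U$ with bounded second derivative. The limit is a continuum membrane which is pinned on a random discrete set. As a consequence we obtain the following power laws. In the first two columns they are asymptotic equalities, with amplitudes that depend on $U$ only through one explicit number.
\[
\begin{array}{c|ccc}
 &\text{free energy, pinned density}&\text{variance}&\text{length scale}\\ \hline
d=2&\eps^{2}&\eps^{-2}&\eps^{-1}\\
d=3&\eps^{6/5}&\eps^{-2/5}&\eps^{-2/5}
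\end{array}
\]

The main difficulty is that the rescaled problem has no small parameter. In the gradient models with $d\geq2$, the number of pinned sites in a correlation volume diverges as $\eps\to0$, and their effect averages out to a mass term. Here this number stays of order one. The pinned sites form a strongly interacting gas, and one has to show that this gas has only one phase. In the one-dimensional pinning model, where the situation is similar, this follows from the renewal structure \cite{Soh}. We deduce it from the fact that a change of activity in the continuum gas is the same as a dilation of space.

\medskip\noindent\textbf{Structure of the paper.} Section~\ref{sec:model} contains the definitions, the main theorems and an outline of the proof. In Section~\ref{sec:general} we collect general estimates. The theorems are proved in Section~\ref{sec:main}.

\section{The model and main results}\label{sec:model}

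\subsection{Basic notations}
Throughout, $d\in\{2,3\}$ and
\[
\kappa:=\frac{4-d}2,\qquad \alpha:=\frac d{d-\kappa}=\frac{2d}{3d-4}.
\]
We write $|\cdot|$ for the Euclidean norm, and also for cardinality or volume. Cubes have their faces parallel to the axes, and $kQ$ is the cube concentric with $Q$ with $k$ times its side. We put $\Lambda_R:=(-R/2,R/2)^d$ and $V_N:=[-N/2,N/2]^d\cap\Z^d$. The letter $e$ runs over the $2d$ unit vectors of $\Z^d$, and
\[
\Delta f(x):=\frac1{2d}\sum_e\big(f(x+e)-f(x)\big).
\]
For two kernels, $G\preceq G'$ means that $G'-G$ is positive semidefinite. For two laws of random sets, $\gamma\prec\gamma'$ means that they have a coupling in which the first set is contained in the second.

The interaction $U\in C^2(\R)$ is even and satisfies
\begin{equation}\label{eq:U}
U(0)=0,\qquad 0<c_-\le U''\le c_+<\infty .
\end{equation}
Let $\sigma^2$ be the variance of the probability density proportional to $\e^{-U}$. The Gaussian model is $U(s)=s^2/2$, with $\sigma=1$. Positive constants $c,C$ may change from line to line. They depend only on $d$ and $U$ unless we indicate otherwise.

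\subsection{The membrane model and statement of the main results}

\begin{definition}[Pinned membrane model]
For a finite set $W\subset\Z^d$ and $\eps\ge0$, let
\[
P_W^\eps(\De\varphi):=\frac1{Z_W^\eps}\exp\Big(-\sum_{x\in\Z^d}U(\Delta\varphi_x)\Big)\prod_{x\in W}\big(\De\varphi_x+\eps\delta_0(\De\varphi_x)\big)\prod_{x\notin W}\delta_0(\De\varphi_x).
\]
For $\eps>0$ we define the mesh, the rescaled pinned set and the rescaled field by
\begin{equation}\label{eq:scaling}
h:=\Big(\frac{\eps}{2d\sigma}\Big)^{\frac2{3d-4}},\qquad \cA:=\{hx:\ x\in W,\ \varphi_x=0\},\qquad \Phi(hx):=\frac{h^\kappa}{2d\sigma}\,\varphi_x .
\end{equation}
The field $\Phi$ is extended from $h\Z^d$ to $\R^d$ by multilinear interpolation.
\end{definition}

We next describe the limit. For a closed set $A\subset\R^d$, let $\cV_A$ be the space of continuous functions $v$ on $\R^d$ which vanish on $A$ and have $\nabla^2v\in L^2$. For all the sets $A$ that we meet, $\|\nabla^2v\|_{L^2}$ is a Hilbert norm on $\cV_A$ for which point evaluations are continuous (Lemma~\ref{lem:poincare}). Let $G^A$ be the reproducing kernel of $\cV_A$. It is the Green's function of the Bilaplacian with zero values on $A$. For a finite set $X\subset A^\cc$ put
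\[
p_A(X):=\det\big[\,2\pi G^A(x,y)\,\big]_{x,y\in X}^{-1/2},\qquad p_A(\emptyset):=1 .
\]
For $z>0$ and a bounded set $B$ at positive distance from $A$, let
\begin{equation}\label{eq:Z}
Z_z(B|A):=\sum_{k\ge0}\frac{z^k}{k!}\int_{B^k}p_A(\{x_1,\dots,x_k\})\,\De x_1\cdots\De x_k .
\end{equation}
This is finite by Lemma~\ref{lem:riemann}. We denote by $\gamma_z(B|A)$ the law on finite subsets of $B$ obtained by normalizing the measure in \eqref{eq:Z}.

\begin{definition}[Pinning process]\label{def:gibbs}
A locally finite set $A\subset\R^d$ is \emph{tempered} if $\dist(x,A)=o(|x|)$ as $|x|\to\infty$. A \emph{pinning process} is a random, almost surely tempered set $\cA_*$ with the following two properties.
\begin{enumerate}
\item[a)] Its intensity measure is bounded by a multiple of Lebesgue measure.
\item[b)] For every open cube $B$, the conditional law of $\cA_*\cap B$ given $\cA_*\setminus B$ is $\gamma_1(B|\cA_*\setminus B)$.
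\end{enumerate}
The associated field $\Phi_*$ is, given $\cA_*$, the continuous centered Gaussian field with covariance $G^{\cA_*}$.
\end{definition}

\begin{theorem}[The continuum model]\label{thm:cont}
There is exactly one pinning process, up to equality in law. It is invariant under all Euclidean motions, has a trivial tail $\sigma$-field, and has an intensity $\rho_*\in(0,\infty)$. For $x\in\R^d$ and $t\geq1$,
\[
\big|E[\Phi_*(0)\Phi_*(x)]\big|\le C\e^{-c|x|},\qquad \e^{-Ct^{d/2}}\le P\big(|\Phi_*(0)|>t\big)\le C\e^{-ct^{d/2}} .
\]
In particular, $\Phi_*$ is not Gaussian.
\end{theorem}

Our main result is that this model governs weak pinning for every $U$.

\begin{theorem}[Scaling limit]\label{thm:limit}
Let $U$ satisfy \eqref{eq:U}. Let $\eps\to0$, and let $W$ vary in any way such that $h\dist(0,W^\cc)\to\infty$. Then under $P^\eps_W$
\[
(\cA,\Phi)\longrightarrow(\cA_*,\Phi_*)\quad\text{in law},
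\]
for the vague topology on point measures and locally uniform convergence of functions.
\end{theorem}

The volume may grow arbitrarily fast. So the theorem also covers the case in which one first takes any subsequential thermodynamic limit and then lets $\eps\to0$.

\begin{theorem}[Critical behavior]\label{thm:crit}
Let $U$ satisfy \eqref{eq:U}.
\begin{enumerate}
\item[a)] If $h\le1$, then for all finite $W$ and all $x,y\in\Z^d$,
\[
\big|E_W^\eps[\varphi_x\varphi_y]\big|\le Ch^{-(4-d)}\e^{-ch|x-y|}.
\]
\item[b)] In the limit of Theorem~\ref{thm:limit}, for every $x\in\R^d$,
\[
h^{-d}P^\eps_W(\varphi_0=0)\to\rho_*,\qquad h^{4-d}E^\eps_W\big[\varphi_0\varphi_{\lfloor x/h\rfloor}\big]\to(2d\sigma)^2E[\Phi_*(0)\Phi_*(x)].
\]
\item[c)] Let $F(\eps)$ be either the upper or the lower limit, as $N\to\infty$, of $|V_N|^{-1}\log(Z^\eps_{V_N}/Z^0_{V_N})$. Then, as $\eps\to0$,
\[
F(\eps)\sim\frac{\rho_*}{\alpha}\Big(\frac\eps{2d\sigma}\Big)^{\alpha}.
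\]
\end{enumerate}
\end{theorem}

\begin{remark}
By b) and c), the ratio of the free energy to the density of pinned sites tends to $1/2$ in $d=2$ and to $5/6$ in $d=3$. For an ideal gas this ratio is $1$.
\end{remark}

\subsection{Proof outline}
Given the pinned set, the field has an even log-concave law. The first step is to show that the pinned set has neither dense clusters nor large holes on the scale $1/h$. Holes are filled from their boundary inwards, as in \cite{DV,IV}. Since the null space of the energy consists of the affine functions, we have to insert several well-separated points in each block. Part a) of Theorem~\ref{thm:crit} then follows from weighted norms and a percolation argument. This is the strategy of \cite{BCK,Sch}. We carry it out with exponential weights in the manner of Agmon \cite{Ag}, applied to the Langevin coupling of Funaki and Spohn \cite{FS}, which allows a non-quadratic $U$.

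The second step is a local central limit theorem for a fixed pinned set. The coupling shows that the boundary condition on a large cube hardly matters. We may therefore choose the one which makes the variables $\Delta\varphi_x$ independent. Their independence also underlies \cite{CD}. It follows that every limit point of $\cA$ is a pinning process.

The last step is uniqueness. In the continuum, one pinned point makes others more likely, as was observed for the Gaussian lattice model in \cite{Sch}. We show that a tempered exterior configuration acts on a large cube at most as strongly as clamping the boundary of that cube. Up to a small loss of activity, it acts at least as strongly as clamping a slightly larger cube. The two comparison models have nearly the same free energy, and by scaling this free energy is a multiple of $z^\alpha$. It is therefore differentiable in $z$. As in the argument of Lebowitz and Martin-L\"of for the Ising model \cite{LM}, monotonicity and differentiability together give uniqueness. No correlation inequality is needed on the lattice.

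\begin{remark}[Outlook]
The method needs $0<\kappa<d$. The first inequality makes the continuum field pointwise defined. The second makes \eqref{eq:Z} finite, and it fails for $d=1$, in agreement with \cite{CD}. We do not determine the value of $\rho_*$ or the optimal constant $c$ in Theorem~\ref{thm:crit}~a). We also obtain no rate of mixing for $\cA_*$, and we do not treat square-well pinning.
\end{remark}

\section{General results on the membrane model}\label{sec:general}

By rescaling the heights we may assume $\sigma=1$. From now on we work on $h\Z^d$ with $h\le1$. We put $\langle u,v\rangle:=h^d\sum_xu(x)v(x)$, with norm $\|\cdot\|$, and
\[
D_ev(x):=h^{-1}\big(v(x+he)-v(x)\big),\qquad\Delta_hv:=h^{-1}\sum_eD_ev .
\]
We write $\nabla v:=(D_ev)_e$, and $\nabla^2v$ for the $d\times d$ matrix of second forward differences. In a norm $\|\cdot\|_Q$ only those differences are counted which use points of $Q$ alone. We have
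\begin{equation}\label{eq:product}
\Delta_h(fg)=f\Delta_hg+g\Delta_hf+\sum_eD_ef\,D_eg .
\end{equation}
For finitely supported $v$, summation by parts gives $\|\nabla^2v\|=\|\Delta_hv\|$ and $\sum_e\langle D_ev,D_eg\rangle=-2\langle v,\Delta_hg\rangle$.

For a cofinite set $A\subset h\Z^d$, let $G_h^A$ be the reproducing kernel of the lattice functions vanishing on $A$, with the norm $\|\nabla^2v\|$. Both on the lattice and in the continuum,
\begin{equation}\label{eq:var}
\sum_{i,j}a_ia_jG^A(x_i,x_j)=\sup\Big\{\Big(\sum_ia_iv(x_i)\Big)^2:\ v|_A=0,\ \|\nabla^2v\|\le1\Big\}.
\end{equation}
In particular $G^A$ decreases when $A$ increases.

We call a cube \emph{good} for $A$ if each of the $3^d$ subcubes obtained by trisecting its sides contains a point of $A$. The next lemma holds on $h\Z^d$ and, with the convention $h=0$, on $\R^d$.

\begin{lemma}\label{lem:poincare}
Let $Q$ be a cube of side $r\geq10h$ which contains a good cube of side at least $r/3$. If $v$ vanishes on $A\cap Q$, then
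\begin{equation}\label{eq:poincare}
r^{-\kappa}\sup_Q|v|+r^{-2}\|v\|_Q+r^{-1}\|\nabla v\|_Q+r^{\frac12-\kappa}\sup_{x\neq y\in Q}\frac{|v(x)-v(y)|}{|x-y|^{1/2}}\le C\|\nabla^2v\|_Q .
\end{equation}
In particular $G^A(x,x)\le Cr^{2\kappa}$ for $x\in Q$. Moreover, for every $x$,
\begin{equation}\label{eq:lnd}
G^A(x,x)\ge c\dist(x,A)^{2\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
Since $d\le3$, the inequalities of Poincar\'e, Sobolev and Morrey give an affine function $p$ such that \eqref{eq:poincare} holds with $v-p$ on the left. On the lattice one applies them to multilinear interpolations. Hence $|p|\le Cr^\kappa\|\nabla^2v\|_Q$ on $A\cap Q$. Choose two opposite corner subcubes of the good cube according to the signs of the components of $\nabla p$. The values of $p$ at points of $A$ in these subcubes differ by at least $r|\nabla p|/9$. So $r|\nabla p|+\sup_Q|p|\le Cr^\kappa\|\nabla^2v\|_Q$, and \eqref{eq:poincare} follows. For \eqref{eq:lnd}, insert in \eqref{eq:var} a smooth bump of radius $\dist(x,A)$ centered at $x$.
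\end{proof}

\begin{corollary}\label{cor:cutoff}
Let $A\subset\R^d$ and $r\le s/10$. Suppose that every cube of side $r$ in $\Lambda_{R+2s}\setminus\overline{\Lambda_R}$ is good. Then there is a smooth function $\theta$, equal to $1$ on $\Lambda_R$ and compactly supported in $\Lambda_{R+2s}$, such that
\[
\|\nabla^2(\theta v)\|\le(1+Cr/s)\|\nabla^2v\|_{\Lambda_{R+2s}}
\]
for every $v\in H^2(\Lambda_{R+2s})$ which vanishes on $A$.
\end{corollary}

\begin{proof}
Take $0\le\theta\le1$ with $|\nabla^j\theta|\le Cs^{-j}$ for $j=1,2$, and with $\nabla\theta$ supported in the middle half of the shell. Cover this support by disjoint cubes of side $r$. By \eqref{eq:poincare}, $\|\nabla^2(\theta v)-\theta\nabla^2v\|\le C(r/s+r^2/s^2)\|\nabla^2v\|_{\Lambda_{R+2s}}$.
\end{proof}

\medskip\noindent\textbf{The field for a fixed pinned set.} In the variables \eqref{eq:scaling} the Hamiltonian is
\[
H_h(\Phi):=\sum_{y\in h\Z^d}U\big(h^{d/2}\Delta_h\Phi(y)\big),
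\]
and the reference measure at each site of $hW$ is proportional to $\De\Phi+h^d\delta_0$. For cofinite $A$, let $\mu^A$ be the probability measure with density $\e^{-H_h}/Z^A$ on the functions vanishing on $A$. For $X\subset hW$ put $\overline X:=X\cup h(\Z^d\setminus W)$. Expanding the reference measure, we see that $\cA$ has a law $\zeta$ with $\zeta(X)$ proportional to $h^{d|X|}Z^{\overline X}$. Given $\cA$, the field has the law $\mu^{\overline\cA}$. Thus, for $x\in hW\setminus X$,
\begin{equation}\label{eq:insert}
\zeta(X\cup\{x\})=h^d\lambda_{\overline X}(x)\,\zeta(X),\qquad\text{where}\quad\lambda_A(x):=Z^{A\cup\{x\}}/Z^A .
\end{equation}
Note that $\lambda_A(x)$ is the density at $0$ of $\Phi(x)$ under $\mu^A$.

\begin{lemma}\label{lem:BL}
The measure $\mu^A$ is even and log-concave, and its covariance lies between $c_+^{-1}G_h^A$ and $c_-^{-1}G^A_h$. For $x\notin A$,
\begin{equation}\label{eq:lambda}
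c\,G^A_h(x,x)^{-1/2}\le\lambda_A(x)\le C\,G_h^A(x,x)^{-1/2}\le C\dist(x,A)^{-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
The Hessian of $H_h$ in the direction $v$ lies between $c_-\|\Delta_hv\|^2$ and $c_+\|\Delta_hv\|^2$. The covariance is at most the mean of the inverse Hessian, by the Brascamp--Lieb inequality \cite{BL}. It is at least the inverse of the mean Hessian, by the Cram\'er--Rao inequality. Marginals of log-concave measures are log-concave, and an even log-concave density $q$ on $\R$ with variance $s^2$ satisfies $1/12\le s^2q(0)^2\le1/2$ \cite{Hen}. The last inequality in \eqref{eq:lambda} is \eqref{eq:lnd}.
\end{proof}

We use two more standard facts about log-concave laws. All moments of a linear functional are bounded in terms of the second. Also, if log-concave densities on $\R^k$ converge weakly to a continuous density, then they converge uniformly \cite[Proposition~2]{CS}.

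The following is a form of the coupling of \cite{FS}.

\begin{lemma}\label{lem:coupling}
For $i=1,2$, let $\mu_i$ have a density proportional to $\e^{-H_i}$ on $\R^{W_i}$, where $W_i$ is finite and $H_i$ is uniformly convex with bounded Hessian. There is a coupling $(\Phi_1,\Phi_2)$ of $\mu_1$ and $\mu_2$ such that $u:=\Phi_1-\Phi_2$ satisfies
\[
E\big[u(y)\big(\partial_yH_1(\Phi_1)-\partial_yH_2(\Phi_2)\big)\big]=0,\qquad y\in W_1\cap W_2 .
\]
\end{lemma}

\begin{proof}
Start the two Langevin dynamics in equilibrium, and drive them by the same Brownian motion at each common site. Then $u(y)^2$ is differentiable in time, and its derivative is $-2$ times the expression in square brackets. So the time average over $[0,T]$ of the expectation in question is $O(1/T)$. The time averages of the joint law have the marginals $\mu_1,\mu_2$, which have Gaussian tails. Any weak limit point of them is a coupling as required.
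\end{proof}

Let $w$ be a deterministic weight. Suppose that the two fields are pinned at the same sites of the support of $w$. Suppose also that, at the other sites of this support, $H_2$ has the same partial derivatives as $H_h(\Phi)$, and $H_1$ the same as $H_h(\Phi)-t\Phi(x)$. We have $\partial_yH_h(\Phi_1)-\partial_yH_h(\Phi_2)=h^d\Delta_h(a\Delta_hu)(y)$ with a random function $a$ taking values in $[c_-,c_+]$. Multiplying the identity of the lemma by $w(y)$ and summing, we get
\begin{equation}\label{eq:energy}
E\big\langle a\Delta_hu,\Delta_h(wu)\big\rangle=t\,w(x)\,E[u(x)].
\end{equation}

\medskip\noindent\textbf{Upper bounds on the pinned set.} The next two lemmas rest on $\kappa<d$. We state them so that they apply to the lattice model and also to discretizations of \eqref{eq:Z}.

\begin{lemma}\label{lem:intensity}
Let $F\subset\R^d$ be closed, let $B\subset\tau\Z^d\setminus F$ be finite, and put $\delta(x):=1\wedge\dist(x,F)$. Let $X$ be a random subset of $B$ whose law $\nu$ satisfies
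\[
\nu(Y\cup\{x\})\le K\tau^d\dist(x,Y\cup F)^{-\kappa}\,\nu(Y),\qquad Y\subset B,\ x\in B\setminus Y .
\]
Then for all $x\in\tau\Z^d\setminus F$,
\[
\tau^{-d}P(x\in X)+E\big[\dist(x,X\cup F)^{-\kappa};\,x\notin X\big]\le C(K)\,\delta(x)^{-\kappa},
\]
where $C(K)$ is increasing in $K$.
\end{lemma}

\begin{proof}
Let $m:=\max_{x\in B}\tau^{-d}\delta(x)^\kappa P(x\in X)$, and let $I(x)$ be the expectation in the statement. The hypothesis gives $\tau^{-d}P(x\in X)\le KI(x)$. Put $M:=m\delta(x)^{-\kappa}$. For $r\le\delta(x)/2$, a union bound gives $P(0<\dist(x,X\cup F)\le r)\le CMr^d$. Hence $I(x)\le r^{-\kappa}+CMr^{d-\kappa}$ for such $r$. With $r:=\min(\delta(x)/2,M^{-1/d})$ we obtain
\[
I(x)\le C\delta(x)^{-\kappa}+CM^{\kappa/d}\le C(1+m^{\kappa/d})\,\delta(x)^{-\kappa}.
\]
Thus $m\le CK(1+m^{\kappa/d})$. As $m$ is finite and $\kappa<d$, this bounds $m$, and then $I(x)$.
\end{proof}

\begin{lemma}\label{lem:riemann}
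Let $B$ be a bounded Jordan measurable set and let $\tau_n\to0$. Let $p_n$ be positive functions on the subsets of $B\cap\tau_n\Z^d$ with $p_n(\emptyset)=1$ and
\[
p_n(X\cup\{x\})\le K\big(1\wedge\dist(x,X)\big)^{-\kappa}p_n(X),\qquad x\notin X .
\]
Suppose that $p_n(X_n)\to p(X)$ whenever the points of $X_n$ converge to distinct interior points of $B$, forming the set $X$. Then, for every $z>0$,
\[
\sum_X(z\tau_n^d)^{|X|}p_n(X)\longrightarrow\sum_{k\geq0}\frac{z^k}{k!}\int_{B^k}p<\infty,
\]
and the corresponding normalized laws converge weakly.
\end{lemma}

\begin{proof}
Let $0<s<d$ and $|X|=k$. Splitting the sum at distance $(k+1)^{-1/d}$ from $X$, we find
\[
\tau_n^d\sum_{x\in B\cap\tau_n\Z^d\setminus X}\big(1\wedge\dist(x,X)\big)^{-s}\le C(B,s)\,(k+1)^{s/d}.
\]
With $s=\kappa$ this shows that the sets with $k$ points contribute at most $C(B,K,z)^k(k!)^{\kappa/d-1}$, which is summable. With $s=3\kappa/2<d$ it shows that, for fixed $k$, the step functions defined by $p_n$ on $k$-tuples are bounded in $L^{3/2}$. They converge almost everywhere, and hence in $L^1$.
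\end{proof}

Factorial bounds of this type are familiar from the theory of Gaussian local times \cite{Pitt}.

\section{Proof of the main results}\label{sec:main}

\subsection{Holes in the pinned set}
We tile $\R^d$ by half-open cubes of side $\ell\geq30$, which we call \emph{blocks}. A block is \emph{bad} if it is not good for $\overline\cA$. Only finitely many blocks are bad.

\begin{lemma}\label{lem:peierls}
For every $q\in(0,1)$ there is $\ell=\ell(q)$ such that, for all $h\le1$, all $W$ and all finite families $S$ of blocks,
\[
P(\text{all blocks of $S$ are bad})\le q^{|S|}.
\]
\end{lemma}

\begin{proof}
Two blocks are adjacent if they share a face. If all blocks of $S$ are bad, let $T\supset S$ be the union of the connected components of bad blocks which meet $S$. Let $J$ be the family of those subcubes of side $\ell/3$ of the blocks of $T$ which contain no point of $\overline\cA$. Then $|J|\ge|T|$. We fix the values of $T$ and $J$ and bound their probability.

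Every block outside $T$ and adjacent to $T$ is good. Order the blocks of $T$ so that each is adjacent to a block outside $T$ or to an earlier one. Going through the blocks in this order, add one lattice point to the pinned set in each subcube of $J$. When a point is added, its block is adjacent to a good block. By Lemma~\ref{lem:poincare}, \eqref{eq:insert} and \eqref{eq:lambda}, the weight of the configuration is multiplied by at least $ch^d\ell^{-\kappa}$. There are at least $c(\ell/h)^d$ choices for the point.

Given $J$, the resulting set determines both the original set and the added points. Therefore
\[
P(T,J)\,(c\ell^{d-\kappa})^{|J|}\le1 .
\]
Take $\ell$ so large that $c\ell^{d-\kappa}\geq1$. There are at most $C^n$ families $T\supset S$ of $n$ blocks all of whose components meet $S$, and at most $2^{3^dn}$ choices of $J$ for each. The probability in the lemma is thus at most $\sum_{n\ge|S|}(C\ell^{\kappa-d})^n$. For large $\ell$ this is at most $q^{|S|}$.
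\end{proof}

A cube of large side $r$ which is not good has an empty subcube, and this subcube contains at least $cr^d$ blocks. Together with Lemma~\ref{lem:poincare} this gives the following.

\begin{corollary}\label{cor:holes}
Uniformly in $h\le1$ and $W$, a given cube of side $r$ fails to be good for $\overline\cA$ with probability at most $C\e^{-cr^d}$. All moments of $G_h^{\overline\cA}(x,x)$ and of $\Phi(x)$ are bounded uniformly in $h$, $W$ and $x$.
\end{corollary}

\subsection{Weighted norms and decay of covariances}
Fix $q\in(0,1)$ so small that
\begin{equation}\label{eq:q}
3^d\,2^{5^d}q^{5^{-d}/2}\le\e^{-1},
\end{equation}
and let $\ell=\ell(q)$. Given a cofinite set $A$, let $\mathcal B$ be the open $\ell$-neighborhood, in the maximum norm, of the union of the blocks which are not good for $A$. Let $\widehat{\mathrm d}_A(x,y)$ be the infimum, over polygonal paths from $x$ to $y$, of the length spent outside $\mathcal B$.

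\begin{lemma}\label{lem:agmon}
There is $\beta>0$ such that for all cofinite $A$ and all $x,y\in h\Z^d$,
\[
\big|\cov_{\mu^A}(\Phi(x),\Phi(y))\big|\le C\,G_h^A(x,x)^{1/2}\,G^A_h(y,y)^{1/2}\,\e^{-\beta\widehat{\mathrm d}_A(x,y)} .
\]
\end{lemma}

\begin{proof}
The function $\widehat{\mathrm d}_A(x,\cdot)$ is $1$-Lipschitz, and locally constant on $\mathcal B$. Mollify it at radius $1$ and subtract a constant. This gives a smooth function $\psi$ with
\[
\psi(x)=0,\qquad|\psi-\widehat{\mathrm d}_A(x,\cdot)|\le2,\qquad|\nabla\psi|+|\nabla^2\psi|\le C,
\]
which is locally constant within distance $\ell-1$ of the bad blocks. By \eqref{eq:product}, for $\beta\le1$ and any $v$,
\[
\big|\e^{\mp\beta\psi}\Delta_h(\e^{\pm\beta\psi}v)-\Delta_hv\big|\le C\beta\,(|v|+|\nabla v|),
\]
and the left side vanishes on bad blocks. Suppose that $v$ vanishes on $A$. Apply \eqref{eq:poincare} to $3Q$ for each good block $Q$ and sum, to get
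\beg{equation}\label{eq:comm}
\big\|\e^{\mp\beta\psi}\Delta_h(\e^{\pm\beta\psi}v)-\Delta_hv\big\|\le C\beta\|\Delta_hv\| .
\end{equation}

Let $\mu_2:=\mu^A$, and let $\mu_1$ be $\mu^A$ tilted by $\e^{t\Phi(x)}$, with $t\neq0$. Use \eqref{eq:energy} with $w=\e^{2\beta\psi}$ and put $v:=t^{-1}\e^{\beta\psi}u$. This gives
\[
E\big\langle a\,\e^{\beta\psi}\Delta_h(\e^{-\beta\psi}v),\ \e^{-\beta\psi}\Delta_h(\e^{\beta\psi}v)\big\rangle=E[v(x)].
\]
For small $\beta$, by \eqref{eq:comm}, the left side is at least $\frac12c_-E\|\Delta_hv\|^2$. By \eqref{eq:var}, $|v(x)|\le G_h^A(x,x)^{1/2}\|\Delta_hv\|$. Hence $E\|\Delta_hv\|^2\le CG^A_h(x,x)$. Using \eqref{eq:var} at $y$,
\[
\big|t^{-1}E[u(y)]\big|=\e^{-\beta\psi(y)}\big|E[v(y)]\big|\le C\e^{-\beta\psi(y)}G_h^A(x,x)^{1/2}G_h^A(y,y)^{1/2}.
\]
As $t\to0$, $t^{-1}E[u(y)]$ converges to the covariance.
\end{proof}

\begin{proposition}\label{prop:decay}
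For $h\le1$, all $W$ and all $x,y\in h\Z^d$, we have $|E[\Phi(x)\Phi(y)]|\le C\e^{-c|x-y|}$.
\end{proposition}

\begin{proof}
Let $n:=\lfloor|x-y|_\infty/\ell\rfloor$. By Corollary~\ref{cor:holes} we may assume $n\geq4$. We claim that
\begin{equation}\label{eq:fpp}
P\big(\widehat{\mathrm d}_{\overline\cA}(x,y)<3^{-d}\ell n/2\big)\le\e^{-n}.
\end{equation}
Take a path from $x$ to $y$ whose length outside $\mathcal B$ is less than $3^{-d}\ell n/2$. Among the blocks that it visits there are distinct blocks $Q_1,\dots,Q_n$, with $x\in Q_1$, such that consecutive ones touch. If $5Q_i$ contains no bad block, then $3Q_i$ is disjoint from $\mathcal B$, and the path has length at least $\ell$ in $3Q_i$. A point lies in at most $3^d$ of the cubes $3Q_i$. So this happens for fewer than $n/2$ indices, and $\bigcup_i5Q_i$ contains at least $5^{-d}n/2$ bad blocks.

There are at most $3^{dn}$ sequences $(Q_i)$, and for each at most $2^{5^dn}$ families of blocks in $\bigcup_i5Q_i$. Lemma~\ref{lem:peierls} and \eqref{eq:q} now give \eqref{eq:fpp}.

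Since $\mu^A$ is centered, $E[\Phi(x)\Phi(y)]$ is the average of the covariances in Lemma~\ref{lem:agmon}. The claim follows from \eqref{eq:fpp}, Corollary~\ref{cor:holes} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A local limit theorem for a fixed pinned set}
We say that $A_n\to A$ \emph{locally} if the counting measures of the sets $A_n$ converge vaguely to that of the locally finite set $A$.

\begin{proposition}\label{prop:clt}
Let $h=h_n\to0$, and let $A_n\subset h_n\Z^d$ be cofinite sets which converge locally to a tempered set $A$. Let $x_n^1,\dots,x_n^k\in h_n\Z^d$ converge to distinct points $x^1,\dots,x^k\notin A$. Then the density of $(\Phi(x_n^i))_{i\le k}$ under $\mu^{A_n}$ converges uniformly to the centered Gaussian density with covariance $(G^A(x^i,x^j))_{i,j\le k}$.
\end{proposition}

\begin{proof}
The limiting covariance is nondegenerate by \eqref{eq:lnd}. By log-concavity it is therefore enough to prove convergence in law. Let $R$ be large, with $\partial\Lambda_R\cap A=\emptyset$ and $x^i\in\Lambda_{R/4}$ for all $i$. Since $A$ is tempered, there is $r=r(R)\geq1$ with $r=o(R)$ such that all cubes of side $r$ in $\Lambda_R$ are good for $A$, and for $A_n$ when $n$ is large.

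\emph{Step 1: a model with independent Laplacians.} Let $\nu_n$ be the law of the field which vanishes outside $\Lambda_R$ and has the Hamiltonian
\[
\sum_{y\in\Lambda_R\cap h\Z^d}U\big(h^{d/2}\Delta_h\Phi(y)\big).
\]
The Dirichlet Laplacian of $\Lambda_R\cap h\Z^d$ is invertible. So under $\nu_n$ the variables $\xi_y:=h^{d/2}\Delta_h\Phi(y)$ in this sum are independent and identically distributed, with mean $0$ and variance $1$. Moreover $\Phi(x)=h^{d/2}\sum_y\Gamma_n(x,y)\xi_y$, where $\Gamma_n$ is the kernel of the inverse Laplacian with respect to $\langle\cdot,\cdot\rangle$.

The eigenfunctions of the Dirichlet Laplacian are products of sines, indexed by vectors $j$ of positive integers with $|j|\le CR/h$. The absolute values of the eigenvalues are at least $c|j|^2/R^2$. It follows that $h^{d/2}\max|\Gamma_n|\le C(R)h^\kappa\log(1/h)\to0$. Since $\sum_j|j|^{-4}<\infty$, it also follows that the covariance of $\nu_n$ converges uniformly to the kernel $N_R$ of the inverse square of the Dirichlet Laplacian of $\Lambda_R$. This is the reproducing kernel of $H^2\cap H^1_0(\Lambda_R)$ with the norm $\|\Delta v\|_{\Lambda_R}=\|\nabla^2v\|_{\Lambda_R}$, where $\Delta$ is here the continuum Laplacian.

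By Lindeberg's theorem, the values of $\Phi$ at the points $x_n^i$ and at the points of $A_n\cap\Lambda_R$ converge jointly to a nondegenerate Gaussian vector. By log-concavity their joint densities converge uniformly. Let $\nu_n'$ be $\nu_n$ conditioned to vanish on $A_n\cap\Lambda_R$. Then, under $\nu_n'$, the vector $(\Phi(x_n^i))_i$ converges in law to a centered Gaussian vector. Its covariance is given by the reproducing kernel $N_R^A$ of the functions in $H^2\cap H_0^1(\Lambda_R)$ which vanish on $A$.

\emph{Step 2: $N_R^A\to G^A$ as $R\to\infty$.} The space $\cV_{A\cup\Lambda_R^\cc}$ embeds isometrically in the spaces belonging to $N_R^A$ and to $G^A$. Conversely, multiplication by the function $\theta$ of Corollary~\ref{cor:cutoff} maps both spaces into $\cV_{A\cup\Lambda_R^\cc}$. It has norm at most $1+Cr/R$ and leaves the values on $\Lambda_{R/2}$ unchanged. By \eqref{eq:var}, on $\Lambda_{R/2}$ both kernels lie between $G^{A\cup\Lambda_R^\cc}$ and $(1+Cr/R)^2G^{A\cup\Lambda_R^\cc}$.

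\emph{Step 3: comparison of $\mu^{A_n}$ and $\nu'_n$.} Couple these measures by Lemma~\ref{lem:coupling}, and let $u$ be the difference of the fields. Odd reflection shows that $\|\nabla^2v\|_{\Lambda_R}^2\le h^d\sum_{y\in\Lambda_R}(\Delta_hv(y))^2$ for lattice functions $v$ vanishing outside $\Lambda_R$. So the Brascamp--Lieb inequality and Lemma~\ref{lem:poincare} bound the variances of both fields in $\Lambda_R$ by $Cr^{2\kappa}$. Therefore
\begin{equation}\label{eq:L2}
R^{-4}E\|u\|^2_{\Lambda_R}\le C(r/R)^{2\kappa}.
\end{equation}

We turn this into a bound on second derivatives. Let $0\le\chi\le1$ be smooth, equal to $1$ on $\Lambda_{R/4}$ and supported in $\Lambda_{R/2}$, with $|\nabla^j\chi|\le CR^{-j}$ for $j=1,2$. Put $m(y):=\max_{|y'-y|\le h}|u(y')|$ for $y\in\Lambda_{3R/4}$ and $m:=0$ elsewhere. Let
\[
T:=R^{-1}\chi|\nabla u|+R^{-2}m .
\]
On $\Lambda_{3R/4}$ we have $h|\nabla u|+h^2|\Delta_hu|\le Cm$. For $j=2,4$, Taylor's formula gives
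\[
|D_e\chi^j|\le CR^{-1}(\chi+h/R)^{j-1},\qquad|\Delta_h\chi^j|\le CR^{-2}(\chi+h/R)^{j-2}.
\]
Hence, by \eqref{eq:product},
\begin{align}
|\Delta_h(\chi^2u)-\chi^2\Delta_hu|&\le CT,\label{eq:c1}\\
|\Delta_hu|\,|\Delta_h(\chi^4u)-\chi^4\Delta_hu|&\le C(\chi^2|\Delta_hu|+T)\,T.\label{eq:c2}
\end{align}
Expanding the left side of $\sum_e\langle D_e(\chi^2u),D_eu\rangle=-2\langle\chi^2u,\Delta_hu\rangle$ gives
\begin{equation}\label{eq:c3}
\|\chi\nabla u\|^2\le C\|m\|\big(\|\chi^2\Delta_hu\|+\|T\|\big).
\end{equation}
Define $I_1,I_2,I_3\geq0$ by $I_1^2=E\|\chi^2\Delta_hu\|^2$, $I_2^2=E\|T\|^2$ and $I_3^2=R^{-4}E\|m\|^2$. By \eqref{eq:energy} with $t=0$ and $w=\chi^4$, and by \eqref{eq:c2}, we have $I_1^2\le C(I_1+I_2)I_2$. So $I_1\le CI_2$. By \eqref{eq:c3}, $I_2^2\le CI_3(I_1+I_2)+CI_3^2$. So $I_2\le CI_3$. Now \eqref{eq:c1} and \eqref{eq:L2} give
\[
E\|\Delta_h(\chi^2u)\|^2\le CI_3^2\le C(r/R)^{2\kappa}.
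\]
The function $\chi^2u$ vanishes on $A_n$. By \eqref{eq:var},
\[
E[u(x^i_n)^2]\le C\,G_h^{A_n}(x_n^i,x_n^i)\,(r/R)^{2\kappa}.
\]
The Green's function here is bounded in $n$ by Lemma~\ref{lem:poincare}, and it does not depend on $R$. Letting $n\to\infty$ and then $R\to\infty$, we conclude by Steps 1 and 2.
\end{proof}

\subsection{Uniqueness of the pinning process}
This subsection concerns the continuum only. Put $\lambda^*_F(x):=(2\pi G^F(x,x))^{-1/2}$. The kernel $G^{F\cup X}$ is obtained from $G^F$ by Gaussian conditioning on the points of $X$. Therefore
\begin{equation}\label{eq:chain}
p_F(X\cup\{x\})=p_F(X)\,\lambda^*_{F\cup X}(x).
\end{equation}
The function $\lambda_F^*(x)$ is increasing in $F$, and it is at most $C\dist(x,F)^{-\kappa}$. By Lemma~\ref{lem:riemann}, $Z_z(B|F)$ and $\gamma_z(B|F)$ are the limits as $\tau\to0$ of their \emph{discretizations}, in which a set $X\subset B\cap\tau\Z^d$ has the weight $(z\tau^d)^{|X|}p_F(X)$. From \eqref{eq:chain} we also get that, under $\gamma_z(B|F)$,
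\begin{equation}\label{eq:gnz}
z\,\partial_z\log Z_z(B|F)=E|X|=z\int_BE\big[\lambda^*_{F\cup X}(x)\big]\,\De x .
\end{equation}

\begin{lemma}\label{lem:compare}
Let $B\subset B'$ be bounded Jordan measurable sets at positive distance from $F$ and $F'$.
\begin{enumerate}
\item[a)] If $z\lambda^*_{F\cup X}(x)\le z'\lambda^*_{F'\cup X}(x)$ for all finite $X\subset B$ and $x\in B\setminus X$, then $\gamma_z(B|F)\prec\gamma_{z'}(B|F')$.
\item[b)] With a constant $C(z)$ which is increasing in $z$,
\[
0\le\log Z_z(B'|F)-\log Z_z(B|F)\le C(z)\int_{B'\setminus B}\big(1\wedge\dist(x,F)\big)^{-\kappa}\De x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove both statements for the discretizations. In a), the hypothesis remains true if $X$ is replaced by a larger set on the right side. So the conditional probability that a site is occupied, given the other sites, is smaller in the first model than in the second whenever the conditions are ordered. This implies stochastic domination by Holley's theorem \cite{Hol}.

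For b), add the sites of $B'\setminus B$ one at a time. Adding $x$ multiplies the partition function by $1+z\tau^dE[\lambda^*_{F\cup X}(x)]$, where the expectation refers to the model before the addition. By Lemma~\ref{lem:intensity} this factor is at most $\exp\big(C(z)\tau^d(1\wedge\dist(x,F))^{-\kappa}\big)$.
\end{proof}

For $0<s<L/2$ let $\Psi_z(L,s):=\log Z_z(\Lambda_{L-2s}|\Lambda_L^\cc)$.

\begin{proposition}\label{prop:free}
There is $f_*\in[0,\infty)$ such that, for all $z>0$ and $L^{-d}\le s_L<L/2$,
\[
\limsup_{L\to\infty}\big|L^{-d}\Psi_z(L,s_L)-f_*z^\alpha\big|\le C(z)\limsup_{L\to\infty}\frac{s_L}L .
\]
\end{proposition}

\begin{proof}
Since $\kappa\le1$, Lemma~\ref{lem:compare}~b) gives
\begin{equation}\label{eq:layer}
|\Psi_z(L,s)-\Psi_z(L,1)|\le C(z)L^{d-1}(s+|\log s|).
\end{equation}
Let $L'>L>2$ and $n:=\lfloor L'/L\rfloor$. Place $n^d$ disjoint translates $Q_i$ of $\Lambda_L$ in $\Lambda_{L'}$, and let $B$ be the union of the corresponding translates of $\Lambda_{L-2}$. The spaces $\cV_{Q_i^\cc}$ are orthogonal subspaces of $\cV_{\Lambda_{L'}^\cc}$, so $\sum_iG^{Q_i^\cc}\preceq G^{\Lambda_{L'}^\cc}$. The determinant is monotone on positive definite matrices. Hence $\log Z_z(B|\Lambda_{L'}^\cc)\le n^d\Psi_z(L,1)$, and by Lemma~\ref{lem:compare}~b),
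\[
\Psi_z(L',1)\le n^d\Psi_z(L,1)+C(z)\big(L'^d/L+LL'^{d-1}\big).
\]
Divide by $L'^d$, let $L'\to\infty$, and then let $L\to\infty$. This shows that $f(z):=\lim_LL^{-d}\Psi_z(L,1)$ exists and is finite.

By \eqref{eq:var}, $G^{tF}(tx,ty)=t^{2\kappa}G^F(x,y)$ for $t>0$. A change of variables in \eqref{eq:Z} then gives
\[
\Psi_z(tL,t)=\Psi_{zt^{d-\kappa}}(L,1).
\]
In view of \eqref{eq:layer}, $t^df(z)=f(zt^{d-\kappa})$. So $f(z)=f(1)z^\alpha$. The proposition follows from \eqref{eq:layer}, with $f_*:=f(1)$.
\end{proof}

\begin{proposition}\label{prop:unique}
Any two pinning processes have the same law. A pinning process has a trivial tail $\sigma$-field and intensity $\rho_*:=\alpha f_*$.
\end{proposition}

\begin{proof}
Fix a cube $O$ and $\eta\in(0,1/10)$. For large $L$ put $B:=\Lambda_{L-2L^{-d}}$ and
\[
\gamma^+:=\gamma_1(B|\Lambda_L^\cc),\qquad\gamma^-:=\gamma_{1-\eta}\big(B\big|\Lambda_{(1+2\eta)L}^\cc\big).
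\]
By Lemma~\ref{lem:compare}~a), $\gamma^-\prec\gamma^+$. Below, $o(1)$ refers to $L\to\infty$.

\emph{Step 1: the two models have nearly the same density.} Let $M^\pm$ be the mean number of points under $\gamma^\pm$. The function $\log Z_z$ is convex in $\log z$, and its derivative is the mean number of points. By Proposition~\ref{prop:free}, $L^{-d}\log Z_z(B|\Lambda_L^\cc)\to f_*z^\alpha$ for all $z$. The limit is differentiable, so the derivatives converge. For the second model the same proposition gives
\[
L^{-d}\log Z_z\big(B\big|\Lambda^\cc_{(1+2\eta)L}\big)=f_*z^\alpha+O(\eta)+o(1),\qquad z\le1 .
\]
We bound $M^-$ from below by the difference quotient between $z=(1-\eta)\e^{-\sqrt\eta}$ and $z=1-\eta$. Altogether,
\begin{equation}\label{eq:M}
L^{-d}M^+=\rho_*+o(1),\qquad L^{-d}M^-\ge\rho_*-C\sqrt\eta-o(1).
\end{equation}
Let $\gamma_b^\pm$ be the translate of $\gamma^\pm$ by $b\in\R^d$, and let $n^\pm(b)$ be its mean number of points in $O$. Then $n^-\le n^+$ and $\int n^\pm(b)\,\De b=|O|M^\pm$. The vectors $b$ with $O\subset b+B$ fill a volume $(1-o(1))L^d$. So for large $L$ there is $b_L$ with
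\begin{equation}\label{eq:b}
O\subset b_L+B,\qquad n^+(b_L)-n^-(b_L)\le C|O|\sqrt\eta .
\end{equation}

\emph{Step 2: they enclose every pinning process.} Let $\cA_*$ be a pinning process, let $|b|_\infty\le L$, and put $F:=\cA_*\setminus(b+B)$. Let $\Omega_{L,b}$ be the event that
\begin{enumerate}
\item[(i)] $F$ has no point in $b+\Lambda_L$, and
\item[(ii)] every cube of side $c_0\eta^2L$ in $b+(\Lambda_{(1+2\eta)L}\setminus\overline{\Lambda_L})$ is good for $F$.
\end{enumerate}
Here $c_0$ is so small that Corollary~\ref{cor:cutoff} applies with $s=\eta L$ and gives a factor at most $1+\eta$. The set $\Lambda_L\setminus B$ has volume $O(1/L)$, and $\cA_*$ has bounded intensity and is tempered. Therefore $P(\Omega_{L,b})\to1$, uniformly in $b$. We claim that
\begin{equation}\label{eq:sandwich}
\gamma_b^-\prec\gamma_1(b+B|F)\prec\gamma_b^+\qquad\text{on }\Omega_{L,b}.
\end{equation}
To simplify the notation take $b=0$. By (i), $F\subset\Lambda_L^\cc$, and the upper bound follows from Lemma~\ref{lem:compare}~a). Now let $X\subset B$ be finite and $v\in\cV_{F\cup X}$. By (ii) and Corollary~\ref{cor:cutoff}, the function $\theta v$ agrees with $v$ on $B$, vanishes on $X\cup\Lambda^\cc_{(1+2\eta)L}$, and has norm at most $(1+\eta)\|\nabla^2v\|$. By \eqref{eq:var}, for $x\in B\setminus X$,
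\[
(1-\eta)\,\lambda^*_{\Lambda_{(1+2\eta)L}^\cc\cup X}(x)\le\lambda^*_{F\cup X}(x).
\]
So Lemma~\ref{lem:compare}~a) gives the lower bound as well.

\emph{Step 3: conclusion.} Take $b=b_L$. On $\Omega_{L,b}$, couple the last two laws in \eqref{eq:sandwich} monotonically. The probability that the two sets differ in $O$ is at most the difference of their mean numbers of points in $O$. This is at most $n^+(b)-n^-(b)$. By \eqref{eq:b}, with probability $1-o(1)$ the conditional law of $\cA_*\cap O$ given $F$ is within $C|O|\sqrt\eta$, in total variation, of the restriction of $\gamma^+_{b_L}$ to $O$.

This restriction is deterministic and does not depend on the pinning process. Since $\eta$ and $O$ are arbitrary, any two pinning processes have the same law. Tail events are determined by $F$, so they are independent of $\cA_*\cap O$ for every $O$. Hence they are trivial.

Finally, \eqref{eq:sandwich} gives $E|\cA_*\cap O|\ge P(\Omega_{L,b})\,n^-(b)$ whenever $b+B$ meets $O$. If $O\subset b+B$, it gives $E[\,|\cA_*\cap O|;\Omega_{L,b}]\le n^+(b)$. Average each inequality over the corresponding $b$, and use \eqref{eq:M} and the integrability of $|\cA_*\cap O|$. Letting $L\to\infty$ and then $\eta\to0$, we get $E|\cA_*\cap O|=\rho_*|O|$.
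\end{proof}

\subsection{Proofs of Theorems \ref{thm:cont}, \ref{thm:limit} and \ref{thm:crit}}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Take a sequence $(\eps_n,W_n)$ as in the theorem, and write $\cA_n$ for the rescaled pinned set. By \eqref{eq:insert}, \eqref{eq:lambda} and Lemma~\ref{lem:intensity}, for $n$ large and $x\in h\Z^d$ in a fixed bounded set,
\begin{equation}\label{eq:near}
P(x\in\cA_n)\le Ch^d,\qquad P\big(0<\dist(x,\overline{\cA_n})\le r\big)\le Cr^d\quad(r\le1).
\end{equation}
So the counting measures of the $\cA_n$ are tight, and every limit point has bounded intensity. By \eqref{eq:insert}, \eqref{eq:lambda} and \eqref{eq:near}, the mean number of points of $\cA_n$ in a unit cube which have another point within distance $r$ is at most $Cr^{d-\kappa}$. Hence a limit point has no multiple points, and we may regard it as a random set $\cA_*$. By Corollary~\ref{cor:holes}, for every $x$,
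\begin{equation}\label{eq:void}
P(\dist(x,\cA_*)>r)\le C\e^{-cr^d}.
\end{equation}
By the Borel--Cantelli lemma, $\cA_*$ is almost surely tempered. Using Skorokhod's representation, we may assume that $\overline{\cA_n}\to\cA_*$ locally, almost surely, along the subsequence.

Let $B$ be an open cube. Almost surely $\cA_*\cap\partial B=\emptyset$. Then $F_n:=\overline{\cA_n}\setminus B$ converges locally to the tempered set $F:=\cA_*\setminus B$, and $\dist(B,F_n)$ stays bounded away from $0$ for large $n$. Given $F_n$, the probability that $\cA_n\cap B=X$ is proportional to $h^{d|X|}p_n(X)$, where
\[
p_n(X):=Z^{F_n\cup X}/Z^{F_n}
\]
is the joint density at the origin of $(\Phi(x))_{x\in X}$ under $\mu^{F_n}$. By \eqref{eq:lambda} and Proposition~\ref{prop:clt}, the functions $p_n$ satisfy the assumptions of Lemma~\ref{lem:riemann} with $p=p_F$. So the conditional laws converge almost surely to $\gamma_1(B|F)$. For bounded continuous functions $g_1,g_2$ of point configurations, dominated convergence gives
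\[
E\big[g_1(\cA_*\cap B)\,g_2(F)\big]=E\Big[g_2(F)\int g_1\,\De\gamma_1(B|F)\Big].
\]
Thus $\cA_*$ is a pinning process. By Proposition~\ref{prop:unique} its law does not depend on the subsequence.

It remains to treat the field. Fix a realization with $\overline{\cA_n}\to\cA_*$. By Proposition~\ref{prop:clt}, the finite-dimensional distributions of $\mu^{\overline{\cA_n}}$ at points outside $\cA_*$ converge to those of the Gaussian field with covariance $G^{\cA_*}$. Every bounded set lies in a cube $Q$ which is good for all large $n$. By Lemmas~\ref{lem:poincare} and~\ref{lem:BL}, the variance of $\Phi(x)-\Phi(y)$ is at most $C(Q)|x-y|$ for $x,y\in Q$. Log-concavity gives the corresponding bounds for all moments, so Kolmogorov's criterion gives tightness in $C(\R^d)$. Hence the conditional law of the field converges almost surely to the conditional law of $\Phi_*$. This proves the joint convergence.
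\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Existence was shown in the previous proof. Uniqueness, tail triviality and the value of the intensity come from Proposition~\ref{prop:unique}. By \eqref{eq:chain}, property b) of Definition~\ref{def:gibbs} for large cubes implies the same property for cubes of any orientation. So the definition is invariant under Euclidean motions, and by uniqueness the law is too. A tempered set is not empty, so $\rho_*>0$.

The moments of $\Phi(x)$ are bounded by Corollary~\ref{cor:holes}. Therefore the covariances converge in Theorem~\ref{thm:limit}, and Proposition~\ref{prop:decay} passes to the limit.

For the tails, write $\Phi_*(0)=G^{\cA_*}(0,0)^{1/2}\xi$, where $\xi$ is an independent standard normal variable. Put $r:=\sqrt t$, so that $r^d=(t/r^\kappa)^2=t^{d/2}$. By \eqref{eq:void} and Lemma~\ref{lem:poincare}, $P(G^{\cA_*}(0,0)>Cr^{2\kappa})\le C\e^{-cr^d}$. This gives the upper bound.

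For the lower bound let $F:=\cA_*\setminus\Lambda_r$. By Lemma~\ref{lem:compare}~a), the integral on the right of \eqref{eq:gnz} is increasing in $z$. Integrating \eqref{eq:gnz} over $z\in(0,1)$ therefore shows that $\log Z_1(\Lambda_r|F)\le E[\,|\cA_*\cap\Lambda_r|\mid F]$. By Jensen's inequality,
\[
P(\cA_*\cap\Lambda_r=\emptyset)=E\big[Z_1(\Lambda_r|F)^{-1}\big]\geq\e^{-\rho_*r^d}.
\]
On this event $G^{\cA_*}(0,0)\geq cr^{2\kappa}$ by \eqref{eq:lnd}, and the lower bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Part a) is Proposition~\ref{prop:decay} in the original variables. The convergence of the covariances in b) follows from Theorem~\ref{thm:limit} and Corollary~\ref{cor:holes}. For the density, \eqref{eq:insert} gives
\[
h^{-d}P_W^\eps(\varphi_0=0)=E\big[\lambda_{\overline\cA}(0);\,0\notin\cA\big].
\]
By \eqref{eq:lambda} and \eqref{eq:near} the integrand is bounded in $L^{3/2}$. In the Skorokhod representation it converges almost surely to $\lambda^*_{\cA_*}(0)$, by Proposition~\ref{prop:clt}. By \eqref{eq:gnz} and translation invariance, $E[\lambda^*_{\cA_*}(0)]=\rho_*$. This proves b).

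For c), write $h(t)$ for the mesh belonging to the pinning strength $t$. We have
\[
\frac1{|V_N|}\log\frac{Z^\eps_{V_N}}{Z^0_{V_N}}=\int_0^\eps\frac1{|V_N|}\sum_{x\in V_N}P^t_{V_N}(\varphi_x=0)\,\frac{\De t}t .
\]
By \eqref{eq:insert} and \eqref{eq:lambda}, $P^t_{V_N}(\varphi_x=0)\le Ch(t)^{d-\kappa}\le Ct$, so the integrand is bounded. Let $\eta>0$. Part b) holds along all sequences, and so it applies to translates of $V_N$. Hence there are $t_0$ and $R$ such that
\[
\big|h(t)^{-d}P^t_{V_N}(\varphi_x=0)-\rho_*\big|\le\eta\qquad\text{if }t\le t_0\text{ and }h(t)\dist(x,V_N^\cc)\geq R .
\]
For fixed $t$, the remaining sites form a vanishing fraction of $V_N$ as $N\to\infty$. By Fatou's lemma, for $\eps\le t_0$ both the upper and the lower limit of the left side lie between the two numbers
\[
(\rho_*\pm\eta)\int_0^\eps h(t)^d\,\frac{\De t}t=\frac{\rho_*\pm\eta}\alpha\,h(\eps)^d .
\]
Since $h(\eps)^d=(\eps/(2d\sigma))^\alpha$ and $\eta$ is arbitrary, this proves c).
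\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.

\bibitem{BB} E. Bolthausen and D. Brydges, Localization and decay of correlations for a pinned lattice free field in dimension two, in \emph{State of the Art in Probability and Statistics}, IMS Lecture Notes Monogr. Ser. 36 (2001), 134--149.

\bibitem{BCK} E. Bolthausen, A. Cipriani and N. Kurt, Exponential decay of covariances for the supercritical membrane model, \emph{Comm. Math. Phys.} 353 (2017), 1217--1240.

\bibitem{BV} E. Bolthausen and Y. Velenik, Critical behavior of the massless free field at the depinning transition, \emph{Comm. Math. Phys.} 223 (2001), 161--203.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

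\bibitem{CD} F. Caravenna and J.-D. Deuschel, Pinning and wetting transition for $(1+1)$-dimensional fields with Laplacian interaction, \emph{Ann. Probab.} 36 (2008), 2388--2433.

\bibitem{CDH} A. Cipriani, B. Dan and R. S. Hazra, The scaling limit of the membrane model, \emph{Ann. Probab.} 47 (2019), 3963--4001.

\bibitem{CDH2} A. Cipriani, B. Dan and R. S. Hazra, Localisation and delocalisation of the integer-valued membrane model, arXiv:2610.41925 (2026).

\bibitem{CS} M. Cule and R. Samworth, Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density, \emph{Electron. J. Stat.} 4 (2010), 254--270.

\bibitem{DV} J.-D. Deuschel and Y. Velenik, Non-Gaussian surface pinned by a weak potential, \emph{Probab. Theory Related Fields} 116 (2000), 359--377.

\bibitem{FS} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997), 1--36.

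\bibitem{Hen} D. Hensley, Slicing convex bodies---bounds for slice area in terms of the body's covariance, \emph{Proc. Amer. Math. Soc.} 79 (1980), 619--625.

\bibitem{Hol} R. Holley, Remarks on the FKG inequalities, \emph{Comm. Math. Phys.} 36 (1974), 227--231.

\bibitem{IV} D. Ioffe and Y. Velenik, A note on the decay of correlations under $\delta$-pinning, \emph{Probab. Theory Related Fields} 116 (2000), 379--389.

\bibitem{LM} J. L. Lebowitz and A. Martin-L\"of, On the uniqueness of the equilibrium state for Ising spin systems, \emph{Comm. Math. Phys.} 25 (1972), 276--282.

\bibitem{Lip} R. Lipowsky, Generic interactions of flexible membranes, in \emph{Handbook of Biological Physics}, Vol.~1, Elsevier, 1995, 521--602.

\bibitem{Pitt} L. D. Pitt, Local times for Gaussian vector fields, \emph{Indiana Univ. Math. J.} 27 (1978), 309--330.

\bibitem{Sak} H. Sakagawa, Localization of a Gaussian membrane model with weak pinning potentials, \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 15 (2018), 1123--1140.

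\bibitem{Sch} F. Schweiger, Pinning for the critical and supercritical membrane model, \emph{Probab. Math. Phys.} 2 (2021), 745--820.

\bibitem{Soh} J. Sohier, Finite size scaling for homogeneous pinning models, \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 6 (2009), 163--177.

\bibitem{Tho} E. Thoma, Thermodynamic and scaling limits of the non-Gaussian membrane model, \emph{Ann. Probab.} 51 (2023), 626--664.

\bibitem{Vel} Y. Velenik, Localization and delocalization of random interfaces, \emph{Probab. Surv.} 3 (2006), 112--169.

\end{thebibliography}
\end{document}
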